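\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\p}{\mathfrak p}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Minimal volume under a Ricci bound and rigidity]
{On the minimal volume of locally symmetric spaces under a lower Ricci
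curvature bound: nonlocal energies, sharp degree inequality and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a locally symmetric metric of noncompact type has the
least volume among all metrics with the same lower bound on the Ricci
curvature. We prove that it does for all but finitely many irreducible
symmetric spaces of each rank. The examples include complex and
quaternionic hyperbolic manifolds of large dimension, for which the
volume entropy cannot give the sharp constant. The inequality holds for
maps of any degree, with a remainder term, and equality characterizes
Riemannian coverings. The proof uses the minimizer of a nonlocal energy
of Maz'ya--Shaposhnikova type.
\end{abstract}

\maketitle

\section{Introduction}

In 1982 Gromov \cite{Gromov} showed that volume and a lower Ricci
curvature bound control the degree of a map into a negatively curved
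manifold. Connell and Farb \cite{CF} later extended this to locally
symmetric targets of higher rank, with some low-dimensional exceptions.
To state these results, let $(M,g_0)$ be a closed oriented $n$-manifold
whose universal cover $X$ is an irreducible symmetric space of noncompact
type, so that $\Ric_{g_0}=-\Lambda g_0$ for some $\Lambda>0$. If $(N,g)$
is a closed oriented $n$-manifold with $\Ric_g\ge-\Lambda g$, then every
continuous map $f:N\to M$ satisfies
\begin{equation}\label{DEG}
\Vol(N,g)\ge\gamma_X\,|\deg f|\,\Vol(M,g_0),\tag{DEG}
\end{equation}
where $\gamma_X>0$ depends only on $X$. The identity map shows that
$\gamma_X\le1$, and the problem is to decide whether one can take
$\gamma_X=1$. For $N=M$ this asks whether $g_0$ has the least volume
allowed by its Ricci curvature. It is the Ricci curvature version of the
minimal volume problem for locally symmetric spaces, for which see
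\cite[Section 1]{CFsurvey}.

For real hyperbolic manifolds the answer was given by Besson, Courtois
and Gallot \cite{BCG}. They proved that in rank one the volume entropy
$h$ satisfies
\begin{equation}\label{BCG}
h(g)^n\Vol(N,g)\ge|\deg f|\,h(g_0)^n\Vol(M,g_0).\tag{BCG}
\end{equation}
Since $h(g)^2\le(n-1)\Lambda$ by Bishop's inequality, \eqref{DEG} follows
with the constant $\big(h(g_0)^2/((n-1)\Lambda)\big)^{n/2}$. This equals
$1$ only in constant curvature. As $n\to\infty$ it tends to $e^{-1/2}$
for complex hyperbolic spaces and to $e^{-3/2}$ for quaternionic ones,
and an extension of \eqref{BCG} to higher rank would not give the sharp
constant either. Beyond constant curvature, the minimality of $g_0$ is
known for complex hyperbolic surfaces, by LeBrun's Seiberg--Witten
estimates \cite{LeBrun}, and in rank one among metrics close to $g_0$
\cite{BCG91}. These two results need only a scalar curvature bound.

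In this paper we prove that \eqref{DEG} holds with $\gamma_X=1$ for
\emph{all but finitely many irreducible symmetric spaces of each rank}
(Theorem \ref{th:degree}), and that equality occurs only for Riemannian
coverings (Theorem \ref{th:rigidity}). Both facts follow from an
inequality with a remainder term (Theorem \ref{th:main}). As far as we
know, the sharp constant had not been determined for any irreducible $X$
of nonconstant curvature and dimension greater than four. In each rank,
finitely many spaces of low dimension are not covered by our argument.

Our construction has a parallel in the approach of Han and Pinamonti \cite{HP} to the
Maz'ya--Shaposhnikova formula \cite{MS}. They observe that a nonlocal
energy forgets the local structure of a space once the mass of its
mollifier has moved far away, and that what remains is controlled by a
lower Ricci bound. We work with maps, and minimize a
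nonlocal energy whose mollifier is an average of heat kernels at large
times. The curvature bound then controls the differential of the
minimizer $F$: at each point, either the Jacobian is very small, or
$|dF|^2$ exceeds $n$ by at most a constant. As in \eqref{BCG}, this loses
a bounded factor. We recover it from the Bochner formula of Eells and
Sampson \cite{ES}, which is sharp for every Einstein metric. The main
work is to show that $F$ is harmonic up to an error which is controlled
by its distance from a local isometry.

The map $F$ is a barycentre map in the sense of \cite{DE,BCG,CF}, and the
Jacobian bound in Lemma \ref{lem:pointwise} follows the eigenvalue
matching of \cite{CF}. Minimizers of nonlocal energies of maps were
studied by Jost \cite{Jost}. The use of the Piola identity in Lemma
\ref{lem:rough} comes from geometric rigidity, see \cite{FJM,KMS}.

\medskip
\noindent{\bf Plan of the paper.}
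Subsection \ref{sect:general} contains the construction of $F$ and the
proof of Theorem \ref{th:main}. In subsection \ref{sect:appl} we deduce
the sharp form of \eqref{DEG} and give examples. The case of equality is
treated in subsection \ref{sect:rigidity}.

\section{Main results}
\subsection{General theory}\label{sect:general}

Manifolds are smooth and connected. We write $|\cdot|$ for the Euclidean
(Hilbert--Schmidt) norm of a tensor, and $\|\cdot\|$ for the operator
norm of a linear map or the total variation of a measure. Two-tensors are
identified with endomorphisms.

Let $\K\in\{\R,\mathbb C,\mathbb H\}$, $\ell=\dim_\R\K$ and $1\le r<q$.
In this subsection $X$ is the symmetric space of $G=SO_0(r,q)$, $SU(r,q)$
or $Sp(r,q)$, respectively. It has rank $r$ and dimension $n=\ell qr$. We
refer to \cite{Eberlein,Helgason} for the standard facts recalled below.
The tangent space at a base point $o$ is $\p=\K^{q\times r}$, with
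$\langle Z,V\rangle=\operatorname{Re}\tr Z^*V$. The product $VZ^*V'$
commutes with the isotropy group and so defines a parallel tensor. The
curvature is given by the nonnegative operators
\begin{equation}\label{eq:curv}
R_VZ:=-R(Z,V)V=VV^*Z+ZV^*V-2VZ^*V .
\end{equation}
Taking the trace we get $\Ric=-\Lambda g_0$ with $\Lambda=\ell(q+r+2)-4$.

Define linear maps $\sigma,\sigma':\p\otimes\p\to\operatorname{End}(\p)$ by
\[
\sigma(V\otimes V')Z=VZ^*V',\qquad\sigma'(V\otimes V')Z=VV'^*Z .
\]
Write $\p=\R^q\otimes\K^r$. Each of these maps is the tensor product of
the isometry $\R^q\otimes\R^q\to\operatorname{End}(\R^q)$ with a map
depending only on $r$ and $\K$. Hence \emph{$\|\sigma\|$ and
$\|\sigma'\|$ do not depend on $q$}.

Let $\Sigma$ be the set of endpoints at infinity of the geodesics from
$o$ whose velocity $U$ satisfies $U^*U=I_r$. It is a $G$-orbit. It is
preserved by all isometries of $X$, because the restricted root system
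has no nontrivial diagram automorphism. For $\theta\in\Sigma$ let
$b_\theta$ be $\sqrt r$ times the Busemann function, with
$b_\theta(o)=0$, and put
\[
U=U(x,\theta):=\nabla b_\theta(x),\qquad\sigma_U:=\sigma(U\otimes U).
\]
The operator $\sigma_U$ is symmetric, has rank $\ell r^2$ and trace
$(2-\ell)r$, and its eigenvalues belong to $\{0,\pm1\}$. The Hessian of
$b_\theta$ is the nonnegative square root of $R_U$, so that
\begin{equation}\label{eq:hess}
\nabla U=I-\sigma_U,\qquad(\nabla U)^2=R_U=I+(\sigma'-2\sigma)(U\otimes U).
\end{equation}
In particular $\nabla_UU=0$ and $\Delta b_\theta=r\alpha$, where
$\alpha=\ell q+\ell-2$. Commuting derivatives gives $\Delta U=-\Lambda U$.

Let $\nu_x$ be the probability measure on $\Sigma$ invariant under the
stabilizer of $x$. Its density is the Poisson kernel, which is harmonic:
\begin{equation}\label{eq:poisson}
\d\nu_x(\theta)=e^{-\alpha b_\theta(x)}\,\d\nu_o(\theta),\qquad
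\Delta e^{-\alpha b_\theta}=0 .
\end{equation}
For a tensor field $\psi(x,\theta)$ on $X$ depending on $\theta$, put
$\overline\psi(x)=\int\psi(x,\theta)\,\d\nu_x$. Since the isotropy
representation is irreducible, $\overline U=0$,
$\overline{U\otimes U}=I/(\ell q)$ and
$\overline{\nabla U}=\alpha I/(\ell q)$.

\begin{assumption}\label{assumption}
\leavevmode
\begin{itemize}
\item[1)] $(M,g_0)$ is a closed oriented manifold with universal cover $X$.
\item[2)] $(N,g)$ is a closed oriented $n$-manifold with
$\Ric_g\ge-\Lambda g$.
\item[3)] $f:N\to M$ is a continuous map of positive degree.
\end{itemize}
\end{assumption}

Let $p_t$ be the kernel of $P_t=e^{t\Delta}$ on the universal cover
$\tilde N$. Our mollifier is the symmetric probability kernel
\[
\rho(y,z):=s\int_{1/s}^{2/s}p_t(y,z)\,\d t,\qquad s:=q^{-3}.
\]
For a measurable $f_*$-equivariant map $F:\tilde N\to X$ we define
\[
\E(F):=\int_N\int_{\tilde N}\beta\big(F(y),F(z)\big)\rho(y,z)\,\d z\,\d y,
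\]
where $\beta(x,x'):=\int\big(b_\theta(x)-b_\theta(x')\big)\,\d\nu_{x'}(\theta)$.
The induced map $N\to M$ is also denoted by $F$.

\begin{theorem}[Volume inequality with remainder]\label{th:main}
There is a universal constant $c_0>0$, and for each $r\ge1$ a number
$q_0(r)$, with the following property. If $q\ge q_0(r)$ and Assumption
\ref{assumption} holds, then $\E$ has a smooth minimizer $F$, homotopic
to $f$, and
\begin{equation}\label{eq:main}
\Vol(N,g)-\deg f\,\Vol(M,g_0)\ge
c_0\int_N\min\big\{1,|F^*g_0-g|^2\big\}.
\end{equation}
\end{theorem}

The proof is divided into five lemmas. To an equivariant map $F$ we
associate the following probability measures on $\Sigma$:
\[
\mu_y^t:=\int_{\tilde N}p_t(y,z)\,\nu_{F(z)}\,\d z,\qquad
\mu_y:=\int_{\tilde N}\rho(y,z)\,\nu_{F(z)}\,\d z .
\]

\begin{lemma}\label{lem:existence}
The energy $\E$ has a smooth minimizer $F$. It is homotopic to $f$ and
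\begin{equation}\label{eq:bar}
\int U(F(y),\theta)\,\d\mu_y(\theta)=0\qquad\text{for all }y\in\tilde N.
\end{equation}
\end{lemma}

\begin{proof}
In this proof the constants may depend on all the data. The function
$\beta$ is invariant under isometries, and the geodesic symmetry at the
midpoint of $x$ and $x'$ shows that it is symmetric. Its Hessian on
$X\times X$ is bounded, by \eqref{eq:hess} and \eqref{eq:poisson}. The
function $\beta(\cdot,x')$ is Lipschitz and strictly convex, with minimum
$0$ at $x'$. Hence $\beta(x,x')\ge c\,\d(x,x')$ when $\d(x,x')\ge1$.

Put $\mathcal B_\mu=\int b_\theta\,\d\mu$. If $\mu$ is an average of
measures $\nu_{x'}$, then $\mathcal B_\mu$ is an average of the functions
$\beta(\cdot,x')-\beta(o,x')$. It has positive definite Hessian and, by
dominated convergence, asymptotic slope at least $c$ along every ray. So
it has a unique critical point, the barycentre of $\mu$.

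Smooth equivariant maps have finite energy, by the Gaussian decay of
$p_t$. Let $(F_j)$ be a minimizing sequence, let $\mu_{j,y}$ be the
associated measures, and put
$\xi_j(y)=\nabla\mathcal B_{\mu_{j,y}}(F_j(y))$. Since $\beta$ and $\rho$
are symmetric and $|\xi_j|\le\sqrt r$,
\[
\E\big(\exp_{F_j}(-\varepsilon\xi_j)\big)\le
\E(F_j)-2\varepsilon\int_N|\xi_j|^2+C\varepsilon^2
\qquad\text{for all }\varepsilon>0.
\]
Thus $\xi_j\to0$ in $L^2$ and, along a subsequence, almost everywhere.

Let $B\subset\tilde N$ be a ball, and let $B'$ be a ball containing $B$
and $\gamma B$ for all $\gamma$ in a finite generating set of $\pi_1N$.
Since $\rho\ge c$ on $B'\times B'$, there are points $x_j$ with
$\int_{B'}\d(x_j,F_j)\le C$. By equivariance
$\d(x_j,f_*(\gamma)x_j)\le C$ for the generators. If $(x_j)$ were
unbounded, $f_*\pi_1N$ would fix a point at infinity. This contradicts
Borel's density theorem, because $\deg f\ne0$ and so $f_*\pi_1N$ has
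finite index in $\pi_1M$. Hence $\d(o,F_j)$ is bounded in
$L^1_{\rm loc}$, and consequently $\mu_{j,y}\ge c(y)\nu_o$.

The maps $y\mapsto\mu_{j,y}$ are equicontinuous in total variation. So we
may assume that $\mu_{j,y}$ converges weakly, for every $y$, to a measure
$\mu_y\ge c(y)\nu_o$. Then $\mathcal B_{\mu_{j,y}}$ converges in
$C^1_{\rm loc}$ to the strictly convex function $\mathcal B_{\mu_y}$. By
Fatou's lemma, for almost every $y$ the sequence $F_j(y)$ has an
accumulation point $F(y)$, which must be the critical point of
$\mathcal B_{\mu_y}$. By convexity, outside any ball centred at $F(y)$
the gradients of $\mathcal B_{\mu_{j,y}}$ are bounded away from zero for
large $j$. Therefore $F_j\to F$ almost everywhere.

It follows that $F$ is a minimizer, that $\mu_y$ are its associated
measures, and that $F(y)$ is almost everywhere the barycentre of $\mu_y$.
This barycentre is smooth in $y$, by parabolic regularity and the
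implicit function theorem. Geodesic interpolation gives the homotopy.
\end{proof}

From now on $F$ is this minimizer. \emph{The letters $C,c$ denote
positive constants depending only on $r$, and $q$ is assumed to be large
in terms of $r$.}

For a tensor field $\psi(x,\theta)$, consider
$\int\psi(x,\theta)\,\d\mu_y(\theta)$ as a function of $(y,x)$. We denote
by $[\psi]$, $\partial[\psi]$ and $\Delta_y[\psi]$ its value, its
differential in $y$ and its Laplacian in $y$, all evaluated afterwards at
$x=F(y)$. Derivatives inside the brackets are taken in $x$. Thus the
covariant derivative of $[\psi]$ along $F$ is
\begin{equation}\label{eq:chain}
\nabla[\psi]=\partial[\psi]+[\nabla\psi]\circ dF .
\end{equation}
Under the bound $\Ric\ge-\Lambda$, the reverse Poincar\'e inequality
\cite[Theorem 4.7.2]{BGL} states that for bounded $u$
\[
|\nabla P_tu|^2\le\frac{\Lambda}{1-e^{-2\Lambda t}}
\big(P_t(u^2)-(P_tu)^2\big).
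\]
Apply it to the components of $u(z)=\int\psi(x,\theta)\,\d\nu_{F(z)}$ and
average in $t$. By Jensen's inequality,
\begin{equation}\label{eq:fisher}
|\partial[\psi]|^2\le(\Lambda+1)\,[\,|\psi|^2\,].
\end{equation}
The heat equation gives
\begin{equation}\label{eq:eta}
|\Delta_y[\psi]|\le\eta\,\sup_\theta|\psi|,\qquad
\eta(y):=s\,\|\mu_y^{2/s}-\mu_y^{1/s}\|.
\end{equation}

We shall use the following quantities. The distortion of $F$ is described by
\begin{gather*}
S:=dF\,dF^{T},\qquad A:=S-I,\qquad w:=\tr A,\qquad J:=\det dF,\\
D:=\min\big\{1,|A|^2+(J-1)^2\big\},\qquad\D:=\int_ND .
\end{gather*}
The anisotropy of $\mu_y$ is described by
\[
H:=\ell q\,[U\otimes U],\qquad K:=[\nabla U]=I-\frac{\sigma(H)}{\ell q},
\qquad T:=|H-I| .
\]
Both $H$ and $K$ are positive definite, and $\tr H=n$. Finally we put
\[
L:=q^{1/4},\qquad\Omega:=\{T\le2L\}\subset N .
\]

\begin{lemma}\label{lem:pointwise}
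On $\{T\ge L\}$ we have $|J|\le\frac12$, and hence $D\ge\frac14$. On
$\Omega$ we have
\begin{equation}\label{eq:pointwise}
\begin{gathered}
\|K^{-1}\|\le2,\qquad\|S\|\le CL,\qquad w\le C,\\
T\le|A|-w+C,\qquad|\nabla H|\le Cq^{3/2}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:bar} and \eqref{eq:chain}, $K\,dF=-\partial[U]$. Applying
\eqref{eq:fisher} to the functions $\langle U,Z\rangle$ we get
\begin{equation}\label{eq:Sprime}
S\le S':=\frac{\Lambda+1}{\ell q}\,K^{-1}HK^{-1},\qquad
1\le\frac{\Lambda+1}{\ell q}\le1+\frac Cq .
\end{equation}
Moreover $I-K=[\sigma_U]$ has trace norm at most $\ell r^2$.

Let $h_1\le\dots\le h_n$ be the eigenvalues of $H$. We use the inequality
\begin{equation}\label{eq:log}
\lambda-\log(1+\lambda)\ge\frac{\lambda^2}{2(1+|\lambda|)},
\qquad\lambda>-1 .
\end{equation}
For $T\ge1$ it gives
$E:=-\log\det H=\sum_i(h_i-1-\log h_i)\ge T/4$.

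Let $Z$ be a unit vector, and let $e\in\K^r$ be an eigenvector of $Z^*Z$
with eigenvalue at least $1/r$. By \eqref{eq:curv}, the matrices $ue^*$
with $u\in\K^q$ and $Z^*u=0$ are eigenvectors of $R_Z$ with the same
eigenvalue. They form a space of dimension at least $n':=\ell(q-r)$.
Since $\nabla U\ge\frac12R_U$ and
$\langle R_UZ,Z\rangle=\langle R_ZU,U\rangle$,
\[
\langle KZ,Z\rangle\ge\frac{\tr(HR_Z)}{2\ell q}
\ge\frac1{2n}\sum_{i\le n'}h_i
\ge c\Big(\prod_{i\le n'}h_i\Big)^{1/n'}\ge c\,e^{-1-E/n'} .
\]
By the bound on the trace norm, at most $2\ell r^2$ eigenvalues of $K$
are smaller than $\frac12$, and the product of the others is at least
$e^{-2\ell r^2}$. So $\det K\ge ce^{-CE/q}$. For $T\ge L$,
\eqref{eq:Sprime} now yields
\[
|J|\le Ce^{-E/2+CE/q}\le Ce^{-L/16}\le\tfrac12 .
\]

On $\Omega$ we have $\|H\|\le3L$ and $|H|\le C\sqrt q$, so
$|K-I|\le Cq^{-1/2}$. Hence $\|K^{-1}\|\le2$ and
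$|S'-H|\le CLq^{-1/2}\le1$, which gives $\|S\|\le CL$. Also
\[
\tr(K^{-2}H)=n+\tr(K^{-2}-I)+\langle K^{-2}-I,H-I\rangle\le n+C .
\]
Therefore $\tr S'\le n+C$ and $w\le C$. Since $S'-S\ge0$,
\[
T\le|A|+|S'-S|+1\le|A|+\tr(S'-S)+1\le|A|-w+C .
\]
Finally $|dF|^2=n+w\le Cq$, so \eqref{eq:chain} and \eqref{eq:fisher}
give $|\nabla H|\le Cq^{3/2}$.
\end{proof}

We now choose a weight for the Bochner formula. Let $\zeta:N\to[0,1]$ be a
smooth function of $T$, equal to $1$ on $\{T\le L\}$ and to $0$ on
$\{T\ge2L\}$, with $|\nabla\zeta|\le Cq^{3/2}$. Put
\[
\phi:=\tfrac12\big((1+|A|^2)^{1/4}-1\big),\qquad z:=\tfrac12w-\phi,
\qquad v:=\zeta e^{z/2}.
\]
Since $w\le C$ on $\Omega$, we have $v^2\le C\zeta^2e^{-\phi}$, and so
\begin{equation}\label{eq:weight}
v\le C\zeta,\qquad v^2|A|^2\le CD .
\end{equation}
On $\{L\le T\le2L\}$, \eqref{eq:pointwise} shows that $|A|\ge L/3$ or
$w\le-L/3$. In both cases $z\le C-c\sqrt L$, so that
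\begin{equation}\label{eq:small}
e^z\le q^{-3}\quad\text{on }\{L\le T\le2L\},\qquad
e^z|\nabla\zeta|^2\le CD\quad\text{on }N .
\end{equation}
Let $\tau=\tr\nabla dF$ be the tension field of $F$.

\begin{lemma}\label{lem:bochner}
There is a universal constant $c_0>0$ such that
\begin{equation}\label{eq:jac}
1-J+\tfrac12v^2w\ge2c_0D\qquad\text{on }N .
\end{equation}
Moreover
\begin{equation}\label{eq:bochner}
\Lambda\int_Nv^2w+\int_N|\nabla v|^2\le CL\int_Nv^2|\tau|^2+C\D .
\end{equation}
\end{lemma}

\begin{proof}
On $\{T\ge L\}$ the left side of \eqref{eq:jac} is at least $\frac14$, by
Lemma \ref{lem:pointwise}, \eqref{eq:small} and $w\ge-n$. On $\{T\le L\}$
it equals
\[
(e^z-J)+(1-e^z+ze^z)+e^z\phi .
\]
Since $\phi\le|A|^2/(4+4|A|)$, applying \eqref{eq:log} to the eigenvalues
of $A$ gives $|J|\le e^z$. So the three terms are nonnegative. If
$|z|\ge1$, the second is at least $1-2/e$. If $|z|\le1$, the second and
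the third bound $z^2$ and $\min\{1,|A|^2\}$ up to universal factors,
while $|J-1|\le(e^z-J)+2|z|$. This proves \eqref{eq:jac}.

For a symmetric tensor $B=\sum\lambda_iZ_i\otimes Z_i$ put
$Q(B)=\sum_{i,j}\lambda_i\lambda_j\langle R_{Z_i}Z_j,Z_j\rangle$. By
\eqref{eq:curv},
\[
Q(B)=\Big|\sum\lambda_iZ_iZ_i^*\Big|^2+\Big|\sum\lambda_iZ_i^*Z_i\Big|^2
-2\langle\sigma(B),B\rangle\ge-C|B|^2 .
\]
Since $X$ is Einstein, $Q(S)=\Lambda n+2\Lambda w+Q(A)$. The Bochner
formula \cite{ES} reads
\[
\tfrac12\Delta|dF|^2=|\nabla dF|^2+\langle\nabla\tau,dF\rangle
+\langle\Ric_g,F^*g_0\rangle+Q(S).
\]
As $\langle\Ric_g,F^*g_0\rangle\ge-\Lambda(n+w)$, we obtain
\begin{equation}\label{eq:ES}
\tfrac12\Delta w\ge|\nabla dF|^2+\dv(dF^T\tau)-|\tau|^2+\Lambda w-C|A|^2 .
\end{equation}
From $|\nabla A|\le2(1+|A|)^{1/2}|\nabla dF|$ we get
$|\nabla\phi|\le|\nabla dF|$. Since
$\frac12v\nabla w=2\nabla v-2e^{z/2}\nabla\zeta+v\nabla\phi$,
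\[
\tfrac12\langle\nabla(v^2),\nabla w\rangle\ge
2|\nabla v|^2-4e^z|\nabla\zeta|^2-v^2|\nabla dF|^2 .
\]
Also $|\langle\nabla(v^2),dF^T\tau\rangle|\le|\nabla v|^2+CLv^2|\tau|^2$.
Multiply \eqref{eq:ES} by $v^2$ and integrate by parts. These two
inequalities, together with \eqref{eq:weight} and \eqref{eq:small}, give
\eqref{eq:bochner}.
\end{proof}

It remains to estimate $\tau$. We first compare $\mu_y$ with
$\nu_{F(y)}$, allowing a loss which is polynomial in $q$. Here it is
essential that the measures $\mu_y$ are built from $F$ itself.

\begin{lemma}\label{lem:rough}
We have
\[
\int_Nv^2\eta^2\le C\D,\qquad
\int_Nv^2\,\|\mu_y-\nu_{F(y)}\|^2\le Cq^6\,\D .
\]
\end{lemma}

\begin{proof}
Since $v\le C\zeta$ and $s=q^{-3}$, both estimates follow from
\begin{equation}\label{eq:hell}
\int_N\zeta^2\,\|\mu^t_y-\nu_{F(y)}\|^2\le Cq^3t\,\D,\qquad t>0 .
\end{equation}
The densities of $\nu_{F(y)}$ and $\mu_y^t$ with respect to $\nu_o$ are
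$u_0=e^{-\alpha b_\theta\circ F}$ and $u_t=P_tu_0$. As $F$ is Lipschitz,
$u_0$ grows at most exponentially, uniformly in $\theta$. So $u_t$ is a
positive classical solution of the heat equation, continuous up to $t=0$.

By \eqref{eq:poisson}, the field $e^{-\alpha b_\theta}U$ is divergence
free on $X$. Pulling back the corresponding closed $(n-1)$-form gives the
Piola identity $\dv\big(u_0\adj(dF)U\big)=0$, where $\adj$ is the
adjugate. Hence
\[
\Delta u_0=\dv(u_0\Xi),\qquad\Xi:=\alpha\big(\adj(dF)-dF^T\big)U .
\]
Where $D\le\frac14$, we have
$\|\adj(dF)-dF^T\|=\|dF^T(JS^{-1}-I)\|\le C\sqrt D$. Everywhere on
$\Omega$, the inequality of arithmetic and geometric means gives
$\|\adj(dF)\|^2\le\big(\frac{n+w}{n-1}\big)^{n-1}\le C$. Thus
\begin{equation}\label{eq:Xi}
|\Xi|^2\le Cq^2LD,\qquad|\nabla\log u_0|^2\le Cq^2L\qquad\text{on }\Omega .
\end{equation}

Put $k=\sqrt{u_tu_0}$ and $\xi=\nabla\log(u_t/u_0)$. Then
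\begin{align*}
\partial_tk&=\Delta k+\tfrac14k|\xi|^2-\tfrac12\sqrt{u_t/u_0}\,\Delta u_0\\
&=\tfrac12\dv\big(k(\xi+2\nabla\log u_0-\Xi)\big)
+\tfrac14k\big(|\xi|^2+\langle\Xi,\xi\rangle\big).
\end{align*}
After integration in $\theta$, all terms descend to $N$. We multiply by
$\zeta^2$, integrate by parts, and absorb the terms linear in $\xi$ into
$\frac14\zeta^2k|\xi|^2$. Since $\int k\,\d\nu_o\le1$,
\[
\frac{\d}{\d t}\int_N\zeta^2\int k\,\d\nu_o\ge
-C\int_N\sup_\theta\Big(\zeta^2|\Xi|^2+|\nabla\zeta|^2
+|\nabla\zeta||\nabla\log u_0|\Big).
\]
The right side is at least $-Cq^3\D$, by \eqref{eq:Xi} and because
$D\ge\frac14$ wherever $\nabla\zeta\ne0$. At $t=0$ we have
$\int k\,\d\nu_o=1$, and the Cauchy--Schwarz inequality gives
$\|\mu_y^t-\nu_{F(y)}\|^2\le8\big(1-\int k\,\d\nu_o\big)$. This proves
\eqref{eq:hell}.
\end{proof}

The next lemma removes the loss. Since $\mu_y$ is almost harmonic in $y$,
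its moments satisfy a system of equations in which each moment depends
only weakly on the following one. It is therefore enough to apply the
rough bound to a single moment of high order.

\begin{lemma}\label{lem:tension}
We have
\[
\int_Nv^2|\tau|^2\le Cq^{-1/2}\int_N|\nabla v|^2+C\D .
\]
\end{lemma}

\begin{proof}
All pointwise estimates below are on $\Omega$.

\emph{Step 1: the moments.} Put
$m_j=[U^{\otimes j}]-\overline{U^{\otimes j}}$. Then $m_0=0$, $m_1=0$ and
$m_2=(H-I)/(\ell q)$. For $j\ge2$,
\[
|[U^{\otimes j}]|^2=\iint\langle U,U'\rangle^j\,\d\mu_y\,\d\mu_y
\le r^{j-2}\,|[U^{\otimes2}]|^2,
\]
and the same holds for $\nu_{F(y)}$. Hence
\begin{equation}\label{eq:moments}
|m_2|\le Cq^{-3/4},\qquad
|m_j|+|[U^{\otimes j}]|\le Cq^{-1/2}\quad(2\le j\le19).
\end{equation}

Define
$\mathcal L_jZ=\ell q\,\overline{\langle U,Z\rangle U^{\otimes j}}$. The
tensors $\mathcal L_j$ and $\overline{U^{\otimes j}}$ are invariant under
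isometries, hence parallel. The function $\mathcal L_jU$ is the
orthogonal projection of $U^{\otimes j}$, in $L^2(\nu_x)$, onto the
linear functions of $U$. So $|\mathcal L_j|^2\le\ell q\,r^j$. By
irreducibility $\mathcal L_j^T\mathcal L_j$ is scalar, and therefore
$\|\mathcal L_j\|\le C$. For $2\le j\le18$ put
\[
\psi_j:=U^{\otimes j}-\overline{U^{\otimes j}}-\mathcal L_jU .
\]
Then $[\psi_j]=m_j$, $\overline{\psi_j}=0$ and
$\overline{U\otimes\psi_j}=0$. The symmetry $U\mapsto-U$ shows that
$\mathcal L_2=0$.

\emph{Step 2: derivatives of $\psi_j$.} Differentiate the identity
$\overline{\psi_j}=0$, using \eqref{eq:poisson} and $\nabla_U\psi_j=0$.
We get $\overline{\nabla\psi_j}=0$ and $\overline{\Delta\psi_j}=0$. By
\eqref{eq:hess}, $\nabla\psi_j$ and $\Delta\psi_j$ are linear expressions
in the tensor powers of $U$. So their $\mu_y$-averages are obtained by
replacing each $U^{\otimes i}$ with $m_i$.

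Up to the order of the factors, $\nabla_ZU^{\otimes j}$ is a sum of $j$
terms $(Z-\sigma_UZ)\otimes U^{\otimes(j-1)}$. Since $|I|=\sqrt n$ and
$\|\sigma\|\le C$, we obtain, using \eqref{eq:moments} for the second line,
\begin{equation}\label{eq:first}
\begin{gathered}
|[\nabla\psi_j]|\le C\big(\sqrt q\,|m_{j-1}|+|m_{j+1}|+|m_2|\big),\\
|[\nabla_Z\psi_j]|\le Cq^{-1/2}|Z| .
\end{gathered}
\end{equation}
Likewise, $\Delta U^{\otimes j}+j\Lambda U^{\otimes j}$ is a sum of
$j(j-1)$ terms $R_U\otimes U^{\otimes(j-2)}$, and
$[\Delta U]=-\Lambda[U]=0$. By \eqref{eq:hess},
\begin{equation}\label{eq:lap}
\big|[\Delta\psi_j]+j\Lambda m_j\big|\le
C\big(\sqrt q\,|m_{j-2}|+|m_j|\big).
\end{equation}

Write $A=\sum\lambda_iZ_i\otimes Z_i$ in an orthonormal basis, and put
$A\cdot\nabla^2=\sum\lambda_i\nabla^2_{Z_i,Z_i}$. Differentiating
$\nabla_ZU=Z-UZ^*U$ gives
\begin{align*}
A\cdot\nabla^2U={}&-\sum\lambda_i\big(Z_iZ_i^*U+UZ_i^*Z_i\big)\\
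&+\sum\lambda_i\big((\sigma_UZ_i)Z_i^*U+UZ_i^*(\sigma_UZ_i)\big).
\end{align*}
The second sum has norm at most $2|A||\sigma_U|\le C|A|$. The first sum
is the image of $U$ under a linear map which is independent of $\theta$
and has norm at most $2\sqrt n|A|$. After averaging, this map acts on
$[U]=0$, or on one factor of $[U^{\otimes j}]$, which has norm at most
$Cq^{-1/2}$. The other terms of $A\cdot\nabla^2U^{\otimes j}$ have the
form $\big((\nabla U)A(\nabla U)\big)\otimes U^{\otimes(j-2)}$, and their
norm is at most $C|A|$. Therefore
\begin{equation}\label{eq:second}
|[A\cdot\nabla^2U]|+|[A\cdot\nabla^2\psi_j]|\le C|A| .
\end{equation}

\emph{Step 3: the tension field.} Put $a_j=\partial[\psi_j]$ and
$a_j'=[\nabla\psi_j]\circ dF$. Taking the Laplacian of \eqref{eq:bar} in
an orthonormal frame $(e_i)$ of $N$, we find
\[
0=K\tau+[A\cdot\nabla^2U]-2\sum_i\sigma\big(a_2(e_i)\big)\,dF(e_i)
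+\Delta_y[U].
\]
The sum has norm at most $C|a_2||dF|\le C\sqrt q\,|a_2|$. By
\eqref{eq:eta}, \eqref{eq:pointwise} and \eqref{eq:second},
\begin{equation}\label{eq:tau}
|\tau|^2\le C\big(q|a_2|^2+|A|^2+\eta^2\big).
\end{equation}

\emph{Step 4: a divergence identity.} Consider the one-form
$Y_j=\langle m_j,a_j-a_j'\rangle$ on $N$. By \eqref{eq:chain},
$\nabla m_j=a_j+a_j'$. The mixed derivatives in $(y,x)$ cancel in
$\dv a_j-\dv a_j'$, and so
\begin{align*}
\dv Y_j={}&|a_j|^2-|a_j'|^2\\
&+\big\langle m_j,\ \Delta_y[\psi_j]-[\Delta\psi_j]
-[A\cdot\nabla^2\psi_j]-[\nabla_\tau\psi_j]\big\rangle .
\end{align*}
We have $|a_j'|^2\le CL\,|[\nabla\psi_j]|^2$ and $j\Lambda\ge2(q-1)$.
From \eqref{eq:eta}, \eqref{eq:first}--\eqref{eq:second} and Young's
inequality we get
\begin{align*}
\dv Y_j\ge{}&|a_j|^2+|a_j'|^2+q|m_j|^2
-\frac Cq\big(|A|^2+\eta^2\big)-\frac C{q^2}|\tau|^2\\
&-CL\big(q|m_{j-1}|^2+|m_{j-2}|^2+|m_{j+1}|^2+|m_2|^2\big).
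\end{align*}

Let $\omega_j=q^{-(j-2)/2}$ and $Y=\sum_{j=2}^{18}\omega_jY_j$. In the
resulting sum, the coefficient of $\omega_j|m_j|^2$ is at least
$q-CL\sqrt q\ge0$ for $2\le j\le18$. Recall that $m_0=0$ and $m_1=0$.
Using \eqref{eq:tau} to absorb the terms in $\tau$, we obtain
\[
\dv Y\ge\frac12\sum_{j=2}^{18}\omega_j\big(|a_j|^2+|a_j'|^2\big)
-\frac Cq\big(|A|^2+\eta^2\big)-\frac{CL}{q^8}\,|m_{19}|^2 .
\]
By \eqref{eq:moments}, $\omega_j|m_j|^2\le Cq^{-3/2}$ for each of these
$j$. Hence
\[
|\langle\nabla(v^2),Y\rangle|\le
\frac{v^2}4\sum_{j=2}^{18}\omega_j\big(|a_j|^2+|a_j'|^2\big)
+Cq^{-3/2}|\nabla v|^2 .
\]
Now $\int_N\dv(v^2Y)=0$ and $|m_{19}|\le C\|\mu_y-\nu_{F(y)}\|$. So
\eqref{eq:weight} and Lemma \ref{lem:rough} give
\[
\int_Nv^2|a_2|^2\le Cq^{-3/2}\int_N|\nabla v|^2+\frac Cq\,\D .
\]
Combining this with \eqref{eq:tau}, \eqref{eq:weight} and Lemma
\ref{lem:rough} proves the assertion.
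\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Insert Lemma \ref{lem:tension} into \eqref{eq:bochner}. Since
$Lq^{-1/2}=q^{-1/4}$, the gradient term is absorbed for large $q$, and
\[
\int_Nv^2w\le\frac{CL}\Lambda\,\D\le Cq^{-3/4}\,\D .
\]
Integrating \eqref{eq:jac}, we conclude that for $q\ge q_0(r)$
\[
\Vol(N,g)-\deg f\,\Vol(M,g_0)=\int_N(1-J)
\ge\big(2c_0-Cq^{-3/4}\big)\D\ge c_0\D .
\]
Since $|A|=|F^*g_0-g|$, this implies \eqref{eq:main}.
\end{proof}

\subsection{Applications and Examples}\label{sect:appl}

The three families considered above contain all but finitely many of the
irreducible symmetric spaces of a given rank. This leads to the sharp
form of \eqref{DEG}.

\begin{theorem}\label{th:degree}
For each $r\ge1$ there is $n_0(r)$ such that the following holds. Let
$(M,g_0)$ be a closed oriented manifold whose universal cover is an
irreducible symmetric space of noncompact type, of rank $r$ and dimension
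$n\ge n_0(r)$, and write $\Ric_{g_0}=-\Lambda g_0$. Let $(N,g)$ be a
closed oriented $n$-manifold with $\Ric_g\ge-\Lambda g$. Then every
continuous map $f:N\to M$ satisfies
\begin{equation}\label{eq:degree}
\Vol(N,g)\ge|\deg f|\,\Vol(M,g_0).
\end{equation}
\end{theorem}

\begin{proof}
By Cartan's classification \cite[Chapter X]{Helgason}, we can choose
$n_0(r)$ so that the universal cover of $M$ is homothetic to one of the
spaces of subsection \ref{sect:general}, with $q\ge q_0(r)$. Rescale $g$
and $g_0$ by the same factor. If $\deg f=0$ there is nothing to prove.
Otherwise orient $N$ so that $\deg f>0$ and apply Theorem \ref{th:main}.
\end{proof}

\begin{example}
Every symmetric space of noncompact type has closed quotients
\cite{Borel}. In the following list $q$ is large, and $g$ is any
Riemannian metric on a closed oriented quotient $M$.
\begin{itemize}
\item[1)] {\bf Real hyperbolic manifolds}: here $n=q$ and $\Lambda=n-1$,
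and we recover the minimal volume theorem of \cite{BCG} in large
dimension.

\item[2)] {\bf Complex hyperbolic manifolds}: here $n=2q$ and the
sectional curvatures of $g_0$ lie in $[-4,-1]$. If $\Ric_g\ge-2(q+1)g$,
then by Theorem \ref{th:degree} and Hirzebruch proportionality
\[
\Vol(M,g)\ge\Vol(M,g_0)=\frac{\pi^q}{(q+1)!}\,|\chi(M)| .
\]
The metric $g$ is not assumed to be K\"ahler, or even Hermitian.

\item[3)] {\bf Quaternionic hyperbolic manifolds}: here $n=4q$. If
$\Ric_g\ge-4(q+2)g$, then in the same way
\[
\Vol(M,g)\ge\frac{\pi^{2q}}{(q+1)(2q+1)!}\,\chi(M).
\]

\item[4)] {\bf Higher rank}: for each $r\ge2$ the theorem applies to the
symmetric spaces of $SO_0(r,q)$, $SU(r,q)$ and $Sp(r,q)$. With the
normalization of subsection \ref{sect:general},
\[
\min_{\Ric_g\ge-(n-1)g}\Vol(M,g)
=\Big(\frac{\ell(q+r+2)-4}{n-1}\Big)^{n/2}\Vol(M,g_0).
\]
\end{itemize}
\end{example}

\begin{remark}
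The threshold $n_0(r)$ does not depend on $M$, $N$, $g$ or $f$, but we
have not computed it, and the value given by the proof is large. The
argument says nothing about dimensions below it, in particular about the
exceptional spaces, nor about reducible spaces. It also does not solve
the minimal volume problem in the normalization $|\mathrm{sec}|\le1$,
which is the one stated in \cite{CFsurvey}.
\end{remark}

\subsection{Rigidity results}\label{sect:rigidity}

Since $F$ is a single smooth map, the case of equality requires no
limiting argument.

\begin{theorem}\label{th:rigidity}
Under the hypotheses of Theorem \ref{th:degree}, equality holds in
\eqref{eq:degree} if and only if $f$ is homotopic to a Riemannian
covering $(N,g)\to(M,g_0)$.

In particular, if $g$ is a metric on $M$ with $\Ric_g\ge-\Lambda g$ and
$\Vol(M,g)\le\Vol(M,g_0)$, then $g=F^*g_0$ for a diffeomorphism $F$
homotopic to the identity.
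\end{theorem}

\begin{proof}
A Riemannian covering gives equality. Conversely, equality forces
$\deg f\ne0$, and we normalize as in the proof of Theorem
\ref{th:degree}. By \eqref{eq:main}, the smooth map $F$ satisfies
$F^*g_0=g$. It is a local isometry between closed manifolds, hence a
Riemannian covering, and it is homotopic to $f$.

For the last assertion take $f=\mathrm{id}$. Equality holds by Theorem
\ref{th:degree}, and a covering of degree one is a diffeomorphism.
\end{proof}

\end{document}
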